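\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{ghypothesis}{Global Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\uM}{\mathrm{M}}
\newcommand{\uU}{\mathrm{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
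\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vd}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eqdef}{\coloneqq}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{Fractional Brownian flows below the exponent $1/(2H)$:
Instability and generic absence of strong solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A differential equation driven by a fractional Brownian motion of Hurst index
$H>1/2$, with an elliptic $\gamma$-Hölder coefficient, has solutions when
$\gamma>1/H-1$. Matsuda and Mayorcas proved pathwise uniqueness when
$\gamma>1/(2H)$ and conjectured that this exponent is optimal. We prove the
conjecture, in every dimension $m\geq2$ and for every exponent between the two
thresholds, and we show that ill-posedness is typical there. For a set of
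divergence-free elliptic coefficients which is open and dense in the Hölder norm,
and also for a prevalent set, the equation has no strong solution from any
starting point, almost every path of the noise carries uncountably many
solutions, and the Euler scheme diverges almost surely. The proof rests on an
entropy bound for the motion of two points in a random volume-preserving flow.
\end{abstract}

\section{Introduction}

A Young Differential Equation (YDE) is an equation
\begin{equation}\label{eq:yde}
  X_t=a+\int_0^t\sigma(X_s)\vd B_s,\quad t\in[0,1],
\end{equation}
whose driver is Hölder continuous with an exponent larger than $1/2$. Here $B$ is
a fractional Brownian motion (fBm) of Hurst index $H>1/2$ in $\RR^m$, and $\sigma$
is a bounded matrix field of class $\cC^\gamma$. The deterministic theory
\cite{young,lyons,davie} gives a meaning to \eqref{eq:yde}, as well as solutions,
when $\gamma>1/H-1$. It gives uniqueness when $\gamma>1/H$. In between,
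A.M.~Davie \cite{davie} showed that this theory cannot provide uniqueness. One
would like to know whether such failures are exceptional.

Two kinds of results suggest that they are. The first goes back to W.~Orlicz
\cite{orlicz}: uniqueness holds for a residual set of coefficients (see
\cite{alibert} for Itô equations). A.~Brault and A.~Lejay \cite{brault3} extended
this to Young and rough equations, together with the convergence of numerical
schemes. The argument needs a dense set of regular coefficients. Smooth fields
are dense in $\cC^\gamma$ for weaker norms, but not for the norm of $\cC^\gamma$.
For the latter, the generic behaviour is described in \cite{chr} as an open
problem even for ordinary differential equations.

Results of the second kind use the randomness of the driver. For Brownian motion,
a fixed coefficient of class $\cC^{1+\epsilon}$ yields almost surely a unique
solution \cite{davie,brault3}. For fBm, T.~Matsuda and A.~Mayorcas \cite{mm},
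improving on \cite{mp}, proved pathwise uniqueness and strong existence for every
uniformly elliptic $\sigma$ with $\gamma>1/(2H)$. They conjectured
\cite[Section~1.1]{mm} that pathwise uniqueness fails in general when
$\gamma<1/(2H)$. The exponent is easy to explain. During a time $h$, the distance
between two solutions which are $h^H$ apart changes by about $h^{H(1+\gamma)}$. If
these changes add up as in a random walk, the distance doubles in a time
$h^{1-2H\gamma}$. These times are summable over dyadic scales exactly when
$\gamma<1/(2H)$.

Equations without strong solutions are classical for Brownian noise: see
B.~Tsirelson \cite{tsirelson}, M.~Barlow \cite{barlow}, and Y.~Le~Jan and
O.~Raimond \cite{lejan} for the Kraichnan flows. The work closest to ours is that
of E.~Hess-Childs and K.~Rowan \cite{hcr}. They show that the uniqueness thresholds
for \emph{additive} Brownian and fractional noise are sharp, by constructing
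time-dependent drifts in which one scale is active at a time. A related
construction for ordinary differential equations is given in \cite{chr}. For a
typical coefficient in \eqref{eq:yde}, all the scales act together, and there is
neither a Markov property nor an Itô formula to compute with.

In this article, we deal with the whole range $1/H-1<\gamma<1/(2H)$ in any
dimension $m\geq2$. The coefficients are periodic and elliptic, with
divergence-free columns. There are three parts.
\begin{itemize}[leftmargin=1em]
\item We prove an \emph{entropy bound} for the motion of two points in a random
volume-preserving flow (Proposition~\ref{prop:entropy}). It does not depend on how
close the points are at the start, so it forces them to separate. The only input
is an approximate integration by parts formula on time intervals of length $h$,
with a weight much smaller than $h^{-1/2}$. Each scale is treated by itself: the
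other scales preserve volume, so they cannot undo its effect.

\item We give a deterministic condition on $\sigma$, called \emph{incoherence},
under which \eqref{eq:yde} is ill-posed (Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}). For every starting point and every weak solution, the
law of $X_t$ given the noise has no atom. Hence \emph{there is no strong solution},
pathwise uniqueness fails, and the Euler scheme diverges almost surely. Two
solutions separate at least like $t^{H/(1-2H\gamma)+\epsilon}$, as the above
heuristic predicts.

\item We show that \emph{incoherence is generic} (Theorem~\ref{thm:generic}). It
holds on an open dense set for the Hölder norm, and on a prevalent set. This
proves the conjecture of Matsuda and Mayorcas. Together with their theorem, it
gives a sharp transition within our class: above $1/(2H)$, every coefficient has
strong solutions, while below $1/(2H)$, the generic one has none.
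\end{itemize}

We do not treat the critical exponent $\gamma=1/(2H)$, and the genericity is
relative to divergence-free coefficients. The negligible sets of paths depend on
$\sigma$, so that nothing is claimed on generic coefficients for one fixed path.
The condition $m\geq2$ is necessary: when $m=1$, an elliptic equation is solved
by composing $X$ with a primitive of $1/\sigma$.

\medskip
\noindent\textbf{Outline.} Section~\ref{sec:def} fixes the setting and defines
incoherence. The entropy bound is proved in Section~\ref{sec:entropy} and applied
to a regularization of \eqref{eq:yde} in Section~\ref{sec:instability}.
Section~\ref{sec:strong} transfers the result to all weak solutions.
Section~\ref{sec:generic} is devoted to genericity. Standard estimates on YDE are
gathered in an appendix.

\section{Definitions and notations}\label{sec:def}

\begin{ghypothesis}[Exponents]
We fix $m\geq2$, $H\in(1/2,1)$ and $\gamma$ such that
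\[
  \frac1H-1<\gamma<\frac1{2H}.
\]
We set $\beta\eqdef H\gamma/2$ and $\theta\eqdef H(1+\gamma)=H+2\beta$. Thus
$\gamma<1$ and $0<\theta-1<H$.
\end{ghypothesis}

\begin{notation}
The fBm $B$ is indexed by $\RR$, vanishes at $0$ and has $m$ independent
components. For a path $x$, we write $x_{s,t}\eqdef x_t-x_s$. The $\alpha$-Hölder
semi-norm is $\|\cdot\|_\alpha$; for paths, it is taken over $[0,1]$. We set
$\osc(f,\rho)\eqdef\sup_{|x-y|\leq\rho}|f(x)-f(y)|$. The closed unit ball of $\RR^m$
is $\uU$. The torus $\uM\eqdef\RR^m/\ZZ^m$ carries its distance $d$ and its
Lebesgue measure. Functions on $\uM$ are identified with periodic functions.
\end{notation}

\begin{notation}[Coefficients]
Let $\cV$ be the Banach space of $\gamma$-Hölder maps
$\sigma:\uM\to\RR^{m\times m}$ whose columns are divergence-free in the sense of
distributions, with the norm $\|\sigma\|_\infty+\|\sigma\|_\gamma$. Let $\cE$ be the
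open subset of \emph{elliptic} coefficients, those which are invertible at every
point.
\end{notation}

We use the notion of solution of \cite{davie}, with the terminology of
\cite{brault3}.

\begin{definition}[D-solution and Euler scheme]
Set $\phi_{t,s}(x)\eqdef x+\sigma(x)B_{s,t}$. A \emph{D-solution} from $a$ is a path
$X$ such that $X_0=a$ and $|X_t-\phi_{t,s}(X_s)|\leq K(t-s)^{\theta'}$ for
$0\leq s\leq t\leq1$, with some $K$ and some $\theta'>1$. The \emph{Euler scheme}
along a partition $\pi=\{t_k\}$ is given by $X^\pi_0=a$ and
$X^\pi_t=\phi_{t,t_k}(X^\pi_{t_k})$ for $t\in[t_k,t_{k+1}]$.
\end{definition}

The D-solutions are the paths which are $H'$-Hölder for all $H'<H$ and satisfy
\eqref{eq:yde} with a Young integral.

\begin{definition}[Weak and strong solutions]\label{def:weak}
A \emph{weak solution} from $a$ is a pair $(B,X)$, where $B$ is an fBm and $X$ is
almost surely a D-solution from $a$, such that for each $t$ the conditional law
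of $X_{|[0,t]}$ given $B$ depends only on $B_{|(-\infty,t]}$. It is \emph{strong} if
$X$ is a measurable function of $B$.
\end{definition}

Weak solutions always exist (Lemma~\ref{lem:euler}).

\begin{notation}[Two-point coefficient]
For $z=(x,y)\in\RR^{2m}$, let
$\Sigma(z)\eqdef\binom{\sigma(x)}{\sigma(y)}\in\RR^{2m\times m}$. Its columns
$\Sigma_1,\dotsc,\Sigma_m$ are divergence-free on $\RR^{2m}$. For
$A\in\RR^{2m\times m}$, $\ell>0$ and a compactly supported
$\vartheta\in\cC^1(\RR^m)$, we define a vector of $\RR^{2m}$ by
\[
  \Gamma^\sigma_{z,A,\ell}(\vartheta)\eqdef\ell^{-\gamma}\int_{\RR^m}
  \big(\partial_2\vartheta(\xi)\,\Sigma_1(z+\ell A\xi)
  -\partial_1\vartheta(\xi)\,\Sigma_2(z+\ell A\xi)\big)\vd\xi .
\]
\end{notation}

\begin{definition}[Incoherent coefficient]\label{def:inc}
A coefficient $\sigma\in\cE$ is \emph{incoherent} if for each $\eta>0$ the
following holds for all small enough $\ell$. For any $z=(x,y)$ with
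$d(x,y)>\ell^{1-\eta}$, any $A$ in the range of $\Sigma$ and any unit vector
$\lambda\in\RR^{2m}$, there is a function $\vartheta$ supported in $\uU$ such that
\[
  \|\vartheta\|_{\cC^1}\leq\ell^{-\eta}
  \quad\text{and}\quad
  \lambda\cdot\Gamma^\sigma_{z,A,\ell}(\vartheta)\geq1 .
\]
The set of incoherent coefficients is denoted by $\cI$.
\end{definition}

\begin{remark}
When $A=\Sigma(z)$, the distribution $\Gamma^\sigma_{z,A,\ell}$ is a rescaled
linearization of the Lie bracket $[\Sigma_1,\Sigma_2]$. Incoherence says that
this bracket is as singular as the exponent $\gamma$ allows, and that its small
scales at two different places are linearly independent. It is a spatial,
two-point relative of the Hölder roughness of \cite{hairerpillai}.
\end{remark}

\section{An entropy bound for volume-preserving flows}\label{sec:entropy}

\begin{notation}[Dyadic noise]\label{not:dyadic}
For $j\geq1$, let $\cD_j$ be the set of the $2^j$ closed dyadic intervals of length
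$2^{-j}$ in $[0,1]$, and let $\cD\eqdef\bigcup_j\cD_j$. Given independent random
variables $(\omega_I)_{I\in\cD}$, we denote by
\begin{itemize}[leftmargin=1em]
\item $\cG_t$ the $\sigma$-field generated by the $\omega_I$ with
$I\not\subset[0,t]$, which decreases with $t$;
\item $\cF_t$ the $\sigma$-field generated by the $\omega_I$ with
$I\not\subset[t,1]$, which increases with $t$.
\end{itemize}
Conditional expectations of random functions are taken by integrating out the
other variables.
\end{notation}

\begin{definition}[Test function]
An \emph{$r$-test function} is a random $\cC^2$ function $\psi$ on $\uM^2$ with
$|\nabla^k\psi|\leq r^{-k}$ for $k=0,1,2$. It is \emph{off-diagonal} if
$\psi(x,y)=0$ whenever $d(x,y)\leq r$.
\end{definition}

\begin{hypothesis}[Integration by parts]\label{hyp:ibp}
Let $(\Psi_{t,s})_{0\leq s\leq t\leq1}$ be a continuous random flow of
volume-preserving homeomorphisms of $\uM^2$ such that $\Psi_{t,s}$ is
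$\cG_s$-measurable. Let $Z_t=(X_t,Y_t)\eqdef\Psi_{t,0}(Z_0)$, where $Z_0$ has a
bounded density and is independent of $(\omega_I)$. There are constants
$0<\epsilon\leq\alpha\leq1$, $0\leq\varsigma<1/2$ and $K$ such that for any
$I=[s,t]\in\cD$, with $h\eqdef t-s$ and $r\eqdef h^\alpha$:
\begin{enumerate}[label=(\alph*)]
\item $\EE\,d(Z_t,Z_u)\leq Kh^\epsilon r$ whenever $|u-t|\leq h$.
\item For any $i\leq2m$ and any $\cG_t$-measurable off-diagonal $r$-test function
$\psi$, there is a $\cG_s$-measurable function $\varphi$ on $\uM^2$ such that
\[
  |\varphi|\leq Kh^{-\varsigma},\qquad
  \EE[\varphi(z)\mid\cG_t]=0\text{ for all }z,\qquad
  |\EE\varphi(Z_t)-r\,\EE\partial_i\psi(Z_t)|\leq Kh^\epsilon .
\]
\end{enumerate}
\end{hypothesis}

\begin{proposition}[Separation of two points]\label{prop:entropy}
Under Hypothesis~\ref{hyp:ibp}, there is a constant $C$, depending only on $m$,
$\epsilon$, $\alpha$, $\varsigma$ and $K$, such that for $t\in(0,1]$ and
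$r\in(0,1/4]$,
\begin{gather}
  \label{eq:sep1}
  \PP(d(X_t,Y_t)\leq r)\leq C\,\frac{\log(4/t)}{\log(1/r)},\\
  \label{eq:sep2}
  \frac2t\int_{t/2}^t\PP(d(X_u,Y_u)\leq r)\vd u
  \leq C\sqrt{\frac{\log(4/t)}{t}}\;r^{(1/2-\varsigma)/\alpha}+Cr^{\epsilon/\alpha}.
\end{gather}
\end{proposition}

\begin{remark}
The point is that $C$ does not depend on the law of $Z_0$. As in J.~Nash's
treatment of parabolic equations \cite{nash}, we bound a monotone quantity by
its own dissipation. Step~1 uses the entropy of random transformations in the
spirit of H.~Furstenberg \cite{furstenberg}. Obtaining regularity of a density
from an approximate integration by parts, as in Step~3, is an idea found in
\cite{debussche}.
\end{remark}

\begin{proof}
Let $p_0$ be the density of $Z_0$. The density of $Z_t$ given $\cG_t$ is
$p_t\eqdef\EE[p_0\circ\Psi_{t,0}^{-1}\mid\cG_t]$. We set
\[
  S(t)\eqdef1+\EE\int p_t\log p_t\in\big[1,1+\log\|p_0\|_\infty\big].
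\]

\emph{Step 1: dissipation of entropy.} Let $s\leq t$. The density of $Z_t$ given
$\cG_s$ is $q\eqdef p_s\circ\Psi_{t,s}^{-1}$. It has the same entropy as $p_s$, and
$\EE[q\mid\cG_t]=p_t$. With Pinsker's inequality,
\[
  S(s)-S(t)=\EE\int q\log\frac q{p_t}\geq\frac12\big(\EE\|q-p_t\|_{L^1}\big)^2 .
\]
In particular, $S$ is non-increasing. For $\varphi$ as in (b), $\EE\int\varphi p_t=0$,
so that
\begin{equation}\label{eq:pinsker}
  |\EE\varphi(Z_t)|=\Big|\EE\int\varphi\,(q-p_t)\Big|
  \leq Kh^{-\varsigma}\sqrt{2(S(s)-S(t))}.
\end{equation}

From now on, we fix $t\in(0,1]$. Let $\tau$ be uniform on $[t/2,t]$ and independent
of everything else. Test functions may depend on $\tau$, provided that they are
$\cG_u$-measurable when $\tau=u$. Set
\[
  M\eqdef\sqrt{4S(t/4)/t}\geq2
  \quad\text{and}\quad
  \mathsf e(r)\eqdef Mr^{(1/2-\varsigma)/\alpha}+r^{\epsilon/\alpha}.
\]
We claim that for any $r\in(0,1]$ and any off-diagonal $r$-test function $\psi$,
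\begin{equation}\label{eq:star}
  |r\,\EE\partial_i\psi(Z_\tau)|\leq C\mathsf e(r).
\end{equation}
As $\psi$ remains an off-diagonal test function for smaller values of $r$, we may
assume that $r=h^\alpha$ with $h=2^{-j}$. If $h>t/8$, then
$\mathsf e(r)\geq M\sqrt h\geq1/2$ and there is nothing to prove. Otherwise, let
$[\tau',\tau'']$ be the last interval of $\cD_j$ contained in $[0,\tau]$. It lies in
$[t/4,t]$, and each interval is selected with probability at most $2h/t$. Hence
$\EE[S(\tau')-S(\tau'')]\leq M^2h$. By (a), replacing $Z_\tau$ by $Z_{\tau''}$ in
\eqref{eq:star} costs at most $Kh^\epsilon$. We then apply (b) and
\eqref{eq:pinsker} on $[\tau',\tau'']$ and average over $\tau$. This gives
\eqref{eq:star}.

\emph{Step 2: mass near the diagonal.} Let $v\in[0,1)$ be the fractional part of
$x_1-y_1$, and let $\Delta_r\eqdef\{\min(v,1-v)\leq r\}$. This set contains
$\{d(x,y)\leq r\}$. Take a smooth non-decreasing function $\chi$ equal to $0$ on
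$(-\infty,1]$ and to $1$ on $[5,\infty)$, with $\chi'\geq1/4$ on $[2,4]$. Take a smooth
$\widetilde\chi\geq0$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,1]$. For
$r\leq1/10$, the function $\psi\eqdef\chi(v/r)\widetilde\chi(v)$ is a bounded multiple
of an off-diagonal $r$-test function, and
$r\partial_1\psi\geq\frac14\ind_{[2r,4r]}(v)-Cr$. Since $r\leq\mathsf e(r)$,
\eqref{eq:star} yields $\PP(v(Z_\tau)\in[2r,4r])\leq C\mathsf e(r)$. The same holds for
$1-v$. As $Z_\tau$ has a density, a sum over dyadic scales gives
\begin{equation}\label{eq:diag}
  \PP(Z_\tau\in\Delta_r)\leq C\mathsf e(r),\quad r\in(0,1].
\end{equation}
With a cut-off, any $r$-test function is a bounded linear combination of an
off-diagonal one and of one supported in $\Delta_{2r}$. Therefore \eqref{eq:star}
holds for \emph{all} $r$-test functions.

\emph{Step 3: regularity of the density.} Let $P_u\eqdef e^{u\Delta}$ be the heat
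semi-group of $\uM^2$ and $f\eqdef\sgn(p_\tau-P_{r^2}p_\tau)$. For $u\leq1$, the function
$\sqrt u\,\partial_iP_uf$ is a bounded multiple of a $\sqrt u$-test function. Thus
\[
  \EE\|p_\tau-P_{r^2}p_\tau\|_{L^1}=-\int_0^{r^2}\EE[\Delta P_uf(Z_\tau)]\vd u
  \leq C\int_0^{r^2}\mathsf e(\sqrt u)\frac{\vd u}u\leq C\mathsf e(r).
\]
Besides, $P_{r^2}p_\tau\leq C_1r^{-2m}$. On the set where $p_\tau>2C_1r^{-2m}$, we have
$p_\tau\leq2|p_\tau-P_{r^2}p_\tau|$. Hence, for some $c>0$ and all $r\in(0,1]$,
\[
  \PP\big(p_\tau(Z_\tau)>2C_1r^{-2m}\big)\leq\min\{1,CMr^c\}.
\]
Integrating this tail estimate,
\[
  S(t)\leq\EE S(\tau)=1+\EE\log p_\tau(Z_\tau)\leq C\log M
  =\frac C2\log\frac{4S(t/4)}t .
\]

\emph{Step 4: conclusion.} The number $N\eqdef\sup_{t\in(0,1]}S(t)/\log(4/t)$ is
finite since $S$ is bounded. The last inequality gives $N\leq C\log(2+N)$, so that
$N\leq C$. Inequality \eqref{eq:sep2} now follows from \eqref{eq:diag}. By convexity,
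the law of $Z_t$ has entropy at most $S(t)-1$. The entropy inequality gives
$\PP(Z_t\in F)\leq S(t)/\log(1/|F|)$ for any Borel set $F$. For $r\leq1/4$, the set
$\{d(x,y)\leq r\}$ has measure at most $r$. This proves \eqref{eq:sep1}.
\end{proof}

\section{Instability of fractional Brownian flows}\label{sec:instability}

In this section and the next one, we fix $\sigma\in\cI$ and a number $\eta$ such that
\begin{equation}\label{eq:eta}
  0<30\eta<\min\{1/2-H\gamma,\ \gamma(\theta-1)\}.
\end{equation}
We set $\varsigma\eqdef H\gamma+11\eta$. Note that $\varsigma<1/2$ and $\beta>15\eta$.

\subsection{Decomposition of the noise}

For each dyadic interval, we extract from $B$ a random \emph{step} followed by a
much smaller random \emph{loop}.

\begin{notation}[Scales]\label{not:scales}
Let $c_*\in(0,1]$. To $I=[s,t]\in\cD_j$, we associate
\[
  h\eqdef2^{-j},\quad r\eqdef h^{H-\eta},\quad \ell\eqdef\frac{c_*h^H}j,\quad
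  \ell'\eqdef h^{4\eta}\ell,\quad h'\eqdef\tfrac12h^{1+4\eta/H},\quad s'\eqdef t-h'.
\]
We fix smooth functions $\chi_0,\chi_1,\chi_2$ on $\RR$. The first is equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1/2,\infty)$. The other two are supported in $[0,1]$ and
satisfy $\int\chi_1\vd\chi_2=1$. Finally,
$\omega_I\eqdef(g_I,g'_I,g''_I,\zeta_I)$, where $g_I\in\RR^m$ and $g'_I,g''_I\in\RR$ are
standard Gaussian, $\zeta_I$ is uniform on $\{-1,1\}^{2m}$, and all these variables are
independent.
\end{notation}

\begin{lemma}[Steps and loops]\label{lem:decomp}
For $c_*$ small enough, there is a Gaussian process $b$, independent of $(\omega_I)$,
such that
\begin{equation}\label{eq:decomp}
  B_v\eqdef b_v+\sum_{I\in\cD}\Big[\ell g_I\,\chi_0\Big(\frac{v-s}h\Big)
  +\ell'g'_I\,\chi_1\Big(\frac{v-s'}{h'}\Big)e_1
  +\ell'g''_I\,\chi_2\Big(\frac{v-s'}{h'}\Big)e_2\Big]
\end{equation}
is an fBm. Set $w_v\eqdef\sum_{I\in\cD}\ell\zeta_I\chi_0((v-s)/h)$. For any $H'<H$, the
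variables $\|b\|_{H'}$, $\|B-b\|_{H'}$ and $\|w\|_{H'}$ have Gaussian tails.
\end{lemma}

\begin{proof}
The Cameron--Martin norm of a path $k$ with $k_0=0$ satisfies
\[
  \|k\|_{\mathrm{CM}}=c_H\Big(\int|\xi|^{2H-1}|\widehat{k'}(\xi)|^2\vd\xi\Big)^{1/2}
  \leq C\|k'\|_{L^2}^{3/2-H}\|k''\|_{L^2}^{H-1/2}.
\]
Write the sum in \eqref{eq:decomp} as $\sum_nG_nk_n$, with independent standard
Gaussian variables $G_n$. Consider the $k_n$ of a given level $j$, type and direction.
Their derivatives have disjoint supports. As $\ell h^{-H}$ and $\ell'h'^{-H}$ are at
most $2c_*/j$, a linear combination of them with coefficients $(c_n)$ has norm at most
$Cc_*j^{-1}(\sum c_n^2)^{1/2}$. By the Cauchy--Schwarz inequality in $j$, for $c_*$
small, $\|\sum_nc_nk_n\|_{\mathrm{CM}}^2\leq\sum_nc_n^2$ for any finite combination.
By duality, $\sum_nL(k_n)^2\leq\EE L(B)^2$ for any finite linear combination $L$ of
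point evaluations. The difference between the covariance of the fBm and that of
the sum is thus a covariance, which defines $b$.

Each coordinate of $b_{s,t}$, $(B-b)_{s,t}$ and $w_{s,t}$ is sub-Gaussian with variance
proxy at most $|t-s|^{2H}$. The last claim follows from Kolmogorov's criterion.
\end{proof}

Until the end of the proof of Theorem~\ref{thm:main}, \emph{we work conditionally on
$b$}. It is then a deterministic path, $H'$-Hölder for all $H'<H$, on which the
constants may depend.

\subsection{Regularized flows}

For $\kappa\in(0,\kappa_0]$, let $\sigma^\kappa$ be a mollification of $\sigma$ such that
$\|\sigma^\kappa-\sigma\|_\infty\leq\kappa^{1/\beta}$. It belongs to $\cV$ and its norm
does not exceed that of $\sigma$. We choose $\kappa_0<1/2$ so small that the inverses
of $\sigma^\kappa$ are uniformly bounded. Let $\Psi$ be the flow on $\uM^2$ of the YDE
\begin{equation}\label{eq:reg}
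  \vd Z_t=\Sigma^\kappa(Z_t)\vd B_t+\kappa\vd w_t ,
\end{equation}
and let $\Phi$ be the flow on $\uM$ of its first component. The flow $\Psi$ preserves
volume (see the appendix). The map $\Psi_{t,s}$ is $\cG_s$-measurable, since the terms
indexed by $I\subset[0,s]$ have no increment after $s$. We start
$Z=(X^\kappa,Y^\kappa)$ from two independent points, uniform in the ball of center $a$
and radius $\kappa$. Given the $\sigma$-field $\cB$ generated by the Gaussian
variables $(g_I,g'_I,g''_I)$, the processes $X^\kappa$ and $Y^\kappa$ are independent
with the same law.

\begin{notation}[Order of magnitude]
For a random variable $R$ and a deterministic $\rho>0$, both depending on $h$, we
write $R\prec\rho$ or $R=O_\prec(\rho)$ if $\|R\|_{L^q}\leq C_{q,\epsilon}h^{-\epsilon}\rho$
for all $q<\infty$ and $\epsilon>0$. The constants must be uniform in $\kappa$, in the
time interval and in the test function.
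\end{notation}

This relation is stable under products, and $1/\ell\prec h^{-H}$. By
Lemmas~\ref{lem:decomp} and~\ref{lem:young}, the $H'$-Hölder semi-norms of the solutions
of \eqref{eq:reg} are bounded by a variable with moments of all orders, uniformly in
$\kappa$ and in the starting point. With the same uniformity,
\begin{equation}\label{eq:local}
  \sup_{s\leq v\leq s+2h}\big|Z_{s,v}-\Sigma^\kappa(Z_s)B_{s,v}-\kappa w_{s,v}\big|\prec h^\theta .
\end{equation}

\subsection{Integration by parts}

We first turn incoherence into an identity, by inverting a Gram matrix as in
Malliavin calculus.

\begin{lemma}[Dual weights]\label{lem:dual}
For $\ell$ small enough, any $A$ in the range of $\Sigma$ and any unit vector
$e\in\RR^{2m}$, there is a smooth function $\Theta(z,\xi)$, defined for $\xi\in\RR^m$ and
$z=(x,y)\in\uM^2$ with $d(x,y)>\ell^{1-\eta}$, which vanishes for $|\xi|\geq2$ and satisfies
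\[
  \Gamma^\sigma_{z,A,\ell}(\Theta(z,\cdot))=e
  \quad\text{and}\quad
  |(\ell\nabla_z)^k\nabla_\xi^{k'}\Theta|\leq\ell^{-\eta}\ \text{ for }k+k'\leq3 .
\]
\end{lemma}

\begin{proof}
Let $0<\eta'<\eta$ and write $\Gamma_z$ for $\Gamma^\sigma_{z,A,\ell}$. Let $k_\rho$ be an
even mollifier supported in the ball of radius $\rho\eqdef\ell^{2\eta'/\gamma}$. Set
\[
  \Omega_z(\xi)\eqdef\Gamma_z(k_\rho(\cdot-\xi))
  \quad\text{and}\quad
  G_z\eqdef\int_\uU\Omega_z\Omega_z^{\top}.
\]
Then $\Gamma_z(k_\rho*f)=\int\Omega_zf$ for any bounded $f$ supported in $\uU$. Given a
unit vector $\lambda$, take $\vartheta$ from Definition~\ref{def:inc} with $\eta'$ in place
of $\eta$. Moving the convolution onto $\Sigma$, we see that
$|\Gamma_z(k_\rho*\vartheta)-\Gamma_z(\vartheta)|\leq C\rho^\gamma\ell^{-\eta'}\leq1/2$. Hence
$\int_\uU(\lambda\cdot\Omega_z)\vartheta\geq1/2$, and
$\lambda\cdot G_z\lambda\geq\ell^{2\eta'}/C$ by the Cauchy--Schwarz inequality. The function
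\[
  \Theta(z,\cdot)\eqdef k_\rho*\big(\ind_\uU\,\Omega_z^\top G_z^{-1}e\big)
\]
satisfies the required identity.

The two $m\times m$ blocks of $A$ have bounded inverses. So, on each block of
$\Sigma(z+\ell A\xi)$, a derivative $\ell\partial_{z_i}$ acts as a bounded combination of
derivatives in $\xi$, which can be moved onto $k_\rho$. Thus
$|(\ell\nabla_z)^k\Omega_z|\leq C\rho^{-1-k}$. The derivatives of $\Theta$ in the statement
are then bounded by $C\ell^{-N\eta'}$, where $N$ depends only on $\gamma$. It remains to
take $N\eta'<\eta$.
\end{proof}

\begin{proposition}\label{prop:ibp}
The solution $Z$ of \eqref{eq:reg} satisfies Hypothesis~\ref{hyp:ibp} with
$\alpha=H-\eta$, $\epsilon=\eta/2$, $\varsigma=H\gamma+11\eta$ and a constant $K$ which does
not depend on $\kappa$.
\end{proposition}

\begin{remark}
The loop moves $Z$ along the bracket $[\Sigma_1,\Sigma_2]$, at a place which is selected
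by the step. Weighting the step by $\Theta$ turns this motion, on average, into a
constant translation.
\end{remark}

\begin{proof}
Condition (a) holds since $|Z_{t,u}|\prec h^H=h^\eta r$. For (b), we fix $I=[s,t]$, $i$ and
$\psi$, we use Notation~\ref{not:scales}, and we drop the index $I$. We may assume that
$h$ is small, since $\varphi=0$ is suitable otherwise. In particular,
$\ell^{-\eta}\leq h^{-\eta}$ and $\ell^{1-\eta}<r$. The $\sigma$-field $\cG_t$, the function
$\psi$ and the point $Z_s$ do not involve $\omega_I$.

\smallskip
\emph{The case $\kappa>h^\beta$.} Take $\varphi\eqdef r(\kappa\ell)^{-1}\zeta^i\psi$. It is
centered given $\cG_t$ and bounded by $Ch^{-\varsigma}$. By \eqref{eq:local},
$Z_t=\bar Z+\kappa\ell\zeta+O_\prec(h^\theta)$, where
$\bar Z\eqdef Z_s+\Sigma^\kappa(Z_s)B_{s,t}+\kappa(w_{s,t}-\ell\zeta)$ does not involve $\zeta$.
A Taylor expansion gives
\[
  \EE\varphi(Z_t)=r\,\EE\partial_i\psi(\bar Z)
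  +O_\prec\Big(\frac{h^\theta}{\kappa\ell}+\frac{\kappa\ell}r\Big)
  =r\,\EE\partial_i\psi(Z_t)+O_\prec(h^\eta).
\]

In the rest of the proof, $\kappa\leq h^\beta$. Thus $\|\sigma^\kappa-\sigma\|_\infty\leq h$.

\smallskip
\emph{Step 1: the weight.} With a deterministic partition of unity, we write
$\psi=\sum_Q\psi_Q$. Here, the $Q$ are cubes of side comparable to $r$ with bounded
overlap, $\psi_Q$ is supported in $Q$, and $|\nabla^k\psi_Q|\leq Cr^{-k}$ for $k\leq2$. Let
$A_Q$ be the value of $\Sigma$ at the center of $Q$. Let $\Theta_Q$ be given by
Lemma~\ref{lem:dual} for $A_Q$ and the $i$-th basis vector $e$ of $\RR^{2m}$. Denote by
$\mathsf n$ the standard Gaussian density on $\RR^m$, and set
\[
  \delta\eqdef\ell^{\gamma-1}\ell'^2=\ell^{1+\gamma}h^{8\eta},\qquad
  \mathsf s\eqdef\frac\pi2\sgn(g'g''),\qquad
  W_Q(z)\eqdef\frac r\delta\,\mathsf s\,\frac{\Theta_Q(z,g)}{\mathsf n(g)}\,\psi_Q(z).
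\]
The function $W_Q$ is well defined because $\psi$ is off-diagonal. It vanishes unless
$|g|\leq2$. Since $r/\delta\leq Cj^2h^{-H\gamma-9\eta}$,
\begin{equation}\label{eq:W}
  |\nabla^kW_Q|\leq Ch^{-\varsigma}\ell^{-k},\quad k=0,1,2.
\end{equation}
The step is complete before $s'$ and the loop is closed, so $B_{s',t}$ does not involve
$\omega_I$. Neither does the event $O\eqdef\{|B_{s',t}|\leq r\}$, whose complement has
probability at most $Ch$. We define
\[
  \varphi(z)\eqdef\ind_O\sum_QW_Q\big(z-A_Q(\ell g+B_{s',t})\big).
\]
This function is $\cG_s$-measurable. A term vanishes unless $Q$ is within $Cr$ of $z$, so
that $|\varphi|\leq Ch^{-\varsigma}$. It depends on $(g',g'')$ only through the factor
$\mathsf s$. Hence $\EE[\varphi(z)\mid\cG_t]=0$.

\smallskip
\emph{Step 2: expansion.} From \eqref{eq:reg}, $Z_t-A_Q(\ell g+B_{s',t})=\bar Z_Q+\widetilde D_Q$, with
\[
  \bar Z_Q\eqdef Z_{s'}-\ell A_Qg+\kappa w_{s',t}
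  \quad\text{and}\quad
  \widetilde D_Q\eqdef\int_{s'}^t\big(\Sigma^\kappa(Z_v)-A_Q\big)\vd B_v .
\]
We compare these two quantities with
\[
  \widehat Z\eqdef Z_s+\Sigma(Z_s)(B_{s,s'}-\ell g)
  \quad\text{and}\quad
  D_Q(z)\eqdef\int_{s'}^t\big(\Sigma(z+A_Q(\ell g+B_{s',v}))-A_Q\big)\vd B_v .
\]
The point $\bar Z_Q$ does not involve $(g',g'')$, and $\widehat Z$ does not involve $(g,g',g'')$.

On $O$, only the cubes within $Cr$ of $Z_t$, of $Z_{s'}+\kappa w_{s',t}$ or of $\widehat Z$
contribute to \eqref{eq:taylor} below. Their number is bounded, and they satisfy
$|A_Q-\Sigma(Z_s)|\prec r^\gamma\leq h^{2\beta-\eta}$. For these cubes, \eqref{eq:local},
Young's inequality \eqref{eq:young} and $\kappa\leq h^\beta$ give
\[
  |\widetilde D_Q|\prec h^{\theta-\eta},\qquad
  |\bar Z_Q-\widehat Z|+\sup_{s'\leq v\leq t}\big|Z_v-\widehat Z-A_Q(\ell g+B_{s',v})\big|\prec h^{H+\beta}.
\]
Set $h_1\eqdef h^{1+\gamma/2}$, so that $h_1^H=h^{H+\beta}$. The difference
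$\widetilde D_Q-D_Q(\widehat Z)$ is an integral $\int_{s'}^tf_v\vd B_v$, where
$\|f\|_\infty\prec h_1^{H\gamma}$ and $\|f\|_{H'\gamma}$ has bounded moments for each $H'<H$. We
cut $[s',t]$ into at most $2h/h_1$ intervals of length at most $h_1$. By \eqref{eq:young},
each of them contributes $O_\prec(h_1^\theta)$. With \eqref{eq:eta},
\[
  |\widetilde D_Q-D_Q(\widehat Z)|\prec hh_1^{\theta-1}=h^{\theta+\gamma(\theta-1)/2}\leq h^{\theta+15\eta}.
\]
From \eqref{eq:W}, we obtain
\begin{multline}\label{eq:taylor}
  \big|W_Q(\bar Z_Q+\widetilde D_Q)-W_Q(\bar Z_Q)-\nabla W_Q(\widehat Z)\cdot D_Q(\widehat Z)\big|\\
  \prec h^{-\varsigma}\big(h^{-H}h^{\theta+15\eta}+h^{-2H}h^{H+\beta}h^{\theta-\eta}\big)
  =h^{4\eta}+h^{\beta-12\eta}\leq2h^{3\eta}.
\end{multline}
The variable $\ind_OW_Q(\bar Z_Q)$ is centered, because of the factor $\mathsf s$. Let $\EE'$
be the integration over $(g,g',g'')$ only. We have shown that
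\begin{equation}\label{eq:first}
  \EE\varphi(Z_t)=\EE\Big[\ind_O\sum_Q\EE'[\nabla W_Q\cdot D_Q](\widehat Z)\Big]+O_\prec(h^{3\eta}).
\end{equation}

\smallskip
\emph{Step 3: the main term.} The field $z\mapsto D_Q(z)$ is continuous and
divergence-free, as the uniform limit of its Riemann sums. Hence, in the sense of
distributions,
\begin{equation}\label{eq:div}
  \EE'[\nabla W_Q\cdot D_Q]=\dive\EE'[W_QD_Q].
\end{equation}
For $v\geq s'$, the increment $B_{s',v}$ does not involve $g$. Integrating first over $g$,
\begin{gather*}
  \EE'[W_QD_Q](z)=\frac r\delta\,\psi_Q(z)\,
  \EE'\Big[\mathsf s\int_{s'}^tF\Big(z,\frac{B_{s',v}}\ell\Big)\vd B_v\Big]\\
  \text{with}\quad
  F(z,u)\eqdef\int\Theta_Q(z,\xi-u)\big(\Sigma(z+\ell A_Q\xi)-A_Q\big)\vd\xi .
\end{gather*}
By Lemma~\ref{lem:dual}, the first two columns of $F$ satisfy
\begin{equation}\label{eq:curl}
  (\partial_{u_1}F_2-\partial_{u_2}F_1)(z,0)=\ell^\gamma\,\Gamma^\sigma_{z,A_Q,\ell}(\Theta_Q(z,\cdot))=\ell^\gamma e .
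\end{equation}
The derivatives of $\Theta_Q$ in $\xi$ have zero integral, and $\Sigma(z+\ell A_Q\xi)$ oscillates by
at most $C\ell^\gamma$ when $\xi$ ranges over a ball of radius $2$. Derivatives in $z$ which
fall on $\Sigma$ are moved onto $\Theta_Q$ block by block, as in the proof of
Lemma~\ref{lem:dual}. Therefore
\begin{equation}\label{eq:F}
  |\nabla_u^2F|+\ell|\nabla_z\nabla_u^2F|\leq C\ell^\gamma h^{-\eta}.
\end{equation}

We expand $F(z,\cdot)$ at $0$. The constant term contributes nothing, since $B_{s',t}$
does not involve $(g',g'')$. For the linear term, the iterated integral
$\int_{s'}^tB^k_{s',v}\vd B^n_v$ is a polynomial of degree two in $(g',g'')$. Only the
monomial $g'g''$ is correlated with $\mathsf s$, and $\EE[\mathsf sg'g'']=1$. As
$\int\chi_1\vd\chi_2=-\int\chi_2\vd\chi_1=1$,
\[
  \EE'\Big[\mathsf s\int_{s'}^tB^k_{s',v}\vd B^n_v\Big]
  =\ell'^2\big(\ind_{(k,n)=(1,2)}-\ind_{(k,n)=(2,1)}\big).
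\]
With \eqref{eq:curl}, the linear term contributes $\ell^{-1}\ell'^2\ell^\gamma e=\delta e$. By
\eqref{eq:F} and \eqref{eq:young}, the contribution of the remainder, and $\ell$ times its
gradient in $z$, are $O_\prec(\ell^{\gamma-2}h^{-\eta}\ell'^3)=O_\prec(\delta h^{3\eta})$. Thus
\[
  \EE'[W_QD_Q]=r\psi_Q\,(e+R_Q)
  \quad\text{with}\quad|R_Q|+\ell|\nabla R_Q|\prec h^{3\eta},
\]
uniformly in $Q$ and on the support of $\psi_Q$. Both sides of \eqref{eq:div} are then
continuous, so that it holds at every point. Summing over $Q$,
\[
  \sum_Q\EE'[\nabla W_Q\cdot D_Q]=r\partial_i\psi+O_\prec(h^{3\eta}r/\ell)=r\partial_i\psi+O_\prec(h^{2\eta}).
\]
We insert this into \eqref{eq:first}. As
$r|\partial_i\psi(\widehat Z)-\partial_i\psi(Z_t)|\prec h^H/r=h^\eta$ and $\PP(O)\geq1-Ch$, this proves (b).
\end{proof}

\section{Absence of strong solutions}\label{sec:strong}

Propositions~\ref{prop:entropy} and~\ref{prop:ibp} show that $X^\kappa$ and $Y^\kappa$ stay apart as
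$\kappa\to0$. To rule out strong solutions, we compare $X^\kappa$ with an arbitrary weak
solution. As in \cite{brault3}, convergence follows from consistency and stability.
Here, stability holds only after averaging over the noise.

\subsection{Stability of the averaged flow}

Fix $T\in(0,1]$ and a function $f$ on $\uM$ with $|f|\leq1$ and $|\nabla f|\leq1$. Fix also a
random variable $G$ with $|G|\leq1$ which depends on finitely many of the Gaussian
variables. For $t\leq T$, we set
\[
  u_t(x)\eqdef\EE[Gf(\Phi_{T,t}(x))\mid\cF_t].
\]
Then $u_s(x)=\EE[u_t(\Phi_{t,s}(x))\mid\cF_s]$ for $s\leq t$. The next lemma is proved by freezing
the coefficient, in the tradition of \cite{stroock}.

\begin{lemma}[Stability]\label{lem:stab}
Let $o(\rho)\eqdef\sup_{t\leq T}\EE\osc(u_t,\rho)$. For any $\nu\in(0,1)$, there is a constant $C$,
independent of $\kappa$, such that $o(\rho)\leq C\rho^\nu$ for all $\rho\in(0,1]$.
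\end{lemma}

\begin{proof}
For a fixed $\kappa$, the number $N\eqdef\sup_{\rho\leq1}o(\rho)/\rho^\nu$ is finite, by \eqref{eq:lip} and
the Gaussian tails in Lemma~\ref{lem:decomp}. Let $h=2^{-j}$ and $\rho\eqdef h^{H+\beta}$. We take $j$
so large that $\rho\leq\ell$ and that $G$ involves no variable of level $j$. Let $t_0\leq t\leq t_0+2h$.
By \eqref{eq:local}, there is a variable $R\prec h^\theta$ such that
\begin{equation}\label{eq:frozen}
  |\Phi_{t,t_0}(y)-y-\sigma^\kappa(x)B_{t_0,t}-\kappa w'_{t_0,t}|\leq R
  \quad\text{whenever }|y-x|\leq\rho ,
\end{equation}
where $w'$ is made of the first $m$ coordinates of $w$.

If $T-t_0\leq2h$, we take $t=T$ and get $\EE\osc(u_{t_0},\rho)\leq\rho+2\EE R\leq C\rho$.

Otherwise, we choose $I=[s,t]\in\cD_j$ contained in $[t_0,t_0+2h]$. The variable $g_I$ is
independent of $\cF_{t_0}$ and does not appear in $u_t$. For $|y-x|\leq\rho$, we set
$A\eqdef\sigma^\kappa(x)$ and $\bar x\eqdef x+A(B_{t_0,t}-\ell g_I)+\kappa w'_{t_0,t}$, which does not involve $g_I$.
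By a change of variable,
\begin{multline*}
  \Big|\int\big(u_t(\bar x+\ell Ag+y-x)-u_t(\bar x+\ell Ag)\big)\mathsf n(g)\vd g\Big|\\
  =\Big|\int\big(u_t(\bar x+\ell Ag)-u_t(\bar x)\big)
  \Big(\mathsf n\Big(g-\frac{A^{-1}(y-x)}\ell\Big)-\mathsf n(g)\Big)\vd g\Big|
  \leq C\frac\rho\ell\osc(u_t,\ell),
\end{multline*}
where we used $\osc(u_t,k\ell)\leq(1+k)\osc(u_t,\ell)$ for $k\geq0$. With \eqref{eq:frozen},
\[
  \osc(u_{t_0},\rho)\leq\EE\Big[C\frac\rho\ell\osc(u_t,\ell)+2\osc(u_t,R)\Bigm|\cF_{t_0}\Big].
\]
As $h^{\beta/2}\rho=h^{\theta-\beta/2}$, we have $\PP(R>h^{\beta/2}\rho)\leq C\rho$. Gathering the two cases,
\[
  o(\rho)\leq C\frac\rho\ell\,o(\ell)+2o(h^{\beta/2}\rho)+C\rho
  \leq\rho^\nu\Big(N\big[C(\rho/\ell)^{1-\nu}+2h^{\beta\nu/2}\big]+C\Big).
\]
The square bracket is at most $1/8$ beyond a level which does not depend on $\kappa$.
Two successive values of $\rho$ differ by a factor less than $4$, and $o$ is non-decreasing
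and bounded by $2$. Hence $N\leq N/2+C$.
\end{proof}

\subsection{Comparison with a weak solution}

Consider a weak solution from $a$, and let $\mathsf K(B,\cdot)$ be the conditional law of its
path given $B$. We realize $B$ by \eqref{eq:decomp}. Given $b$ and $(\omega_I)$, we draw two independent
paths $X$ and $Y$ with law $\mathsf K(B,\cdot)$. The path $B_{|(-\infty,t]}$ is determined by $b$ and $\cF_t$.
So, for almost every $b$, the law of $X_t$ given $(\omega_I)$ is $\cF_t$-measurable for all dyadic
$t$, and then for all $t$ by continuity. We fix such a $b$, for which $X$ is also almost surely a
D-solution. For any bounded function $U(x)$ which depends on $(\omega_I)$, we then have
\begin{equation}\label{eq:adapted}
  \EE\,U(X_t)=\EE\big[\EE[U\mid\cF_t](X_t)\big].
\end{equation}

\begin{lemma}[Convergence]\label{lem:conv}
For any $T\in(0,1]$ and any smooth $f$ on $\uM$, the variable $\EE[f(X^\kappa_T)\mid\cB]$ converges
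weakly in $L^2$ to $\EE[f(X_T)\mid\cB]$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
By density, it is enough to prove that $\EE[Gf(X^\kappa_T)]\to\EE[Gf(X_T)]$ for $f$ and $G$ as above.
Choose $\theta'<\theta$ and $\nu<1$ with $\theta'\nu>1$. Let $\pi$ be a uniform partition of $[0,T]$ of mesh
$h$, and let $\kappa\leq h$. By \eqref{eq:adapted}, $\EE[Gf(X_T)]=\EE u_T(X_T)$ and
$\EE u_s(X_s)=\EE u_t(\Phi_{t,s}(X_s))$. Thus
\[
  \EE[Gf(X_T)]-\EE u_0(a)=\sum_{[s,t]\in\pi}\EE\big[u_t(X_t)-u_t(\Phi_{t,s}(X_s))\big].
\]
By Lemma~\ref{lem:young}, both $X_t$ and $\Phi_{t,s}(X_s)$ are equal to $\phi_{t,s}(X_s)+O_\prec(h^\theta)$. Their
distance exceeds $h^{\theta'}$ with probability at most $Ch^2$. By Lemma~\ref{lem:stab}, the sum is
bounded by $C(h^{\theta'\nu-1}+h)$. Moreover, $\EE[Gf(X^\kappa_T)]=\EE u_0(X^\kappa_0)$ differs from $\EE u_0(a)$
by at most $C\kappa^\nu$. We let $\kappa$, and then $h$, tend to $0$.
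\end{proof}

\subsection{The main result}

\begin{theorem}[The noise does not determine the solution]\label{thm:main}
Let $\sigma$ be incoherent, let $a\in\RR^m$, and let $(B,X)$ be any weak solution of
\eqref{eq:yde} from $a$.
\begin{enumerate}[label=(\roman*)]
\item For each $t\in(0,1]$, the conditional law of $X_t$ given $B$ has almost surely no atom.
\item Let $Y$ be a copy of $X$, conditionally independent of $X$ given $B$, and let
$\upsilon>H/(1-2H\gamma)$. Almost surely, $\sup_{s\leq t}|X_s-Y_s|\geq t^\upsilon$ for all small enough $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
We still argue conditionally on $b$. For $\rho\leq r\leq1/4$, let $k_\rho$ be the heat kernel of
$\uM$ at time $\rho^2$, divided by its value at $0$. Its Fourier coefficients are non-negative, and
\[
  C^{-1}\ind_{\{d(x,0)\leq\rho\}}\leq k_\rho(x)\leq\ind_{\{d(x,0)\leq r\}}+C\rho/r .
\]
By conditional independence,
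\[
  \EE k_\rho(X_t-Y_t)=\sum_{n\in\ZZ^m}\widehat k_\rho(n)\,
  \EE\big|\EE[e^{2\pi\mathrm i\,n\cdot X_t}\mid\cB]\big|^2 ,
\]
and the same formula holds for $(X^\kappa,Y^\kappa)$. The $L^2$ norm is weakly lower
semi-continuous. Lemma~\ref{lem:conv} and Fatou's lemma then give
\begin{equation}\label{eq:lsc}
  \PP(d(X_t,Y_t)\leq\rho)\leq C\liminf_{\kappa\to0}\PP(d(X^\kappa_t,Y^\kappa_t)\leq r)+C\rho/r .
\end{equation}
By Proposition~\ref{prop:ibp}, the bounds \eqref{eq:sep1} and \eqref{eq:sep2} hold for $(X^\kappa,Y^\kappa)$,
uniformly in $\kappa$. We insert \eqref{eq:sep1} into \eqref{eq:lsc} and let $\rho$, and then $r$, tend to
$0$. We get $\PP(X_t=Y_t)=0$. After integration over $b$, this is (i).

For (ii), we choose $\eta$ so small that $\upsilon'\eqdef H(1+\eta)/(1-2\varsigma)<\upsilon$. For small $t$, we set
$h\eqdef t^{(1+\eta)/(1-2\varsigma)}$, $r\eqdef h^{H-\eta}$ and $\rho\eqdef h^H=t^{\upsilon'}$. The right-hand side of
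\eqref{eq:sep2} and $\rho/r$ are both at most $Ct^{\eta/4}$. Averaging \eqref{eq:lsc} over $[t/2,t]$ and
using Fatou's lemma,
\[
  \PP\Big(\sup_{s\leq t}|X_s-Y_s|\leq t^{\upsilon'}\Big)\leq Ct^{\eta/4}.
\]
We conclude by the Borel--Cantelli lemma along $t=2^{-n}$ and by monotonicity.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\sigma$ be incoherent. For every starting point $a\in\RR^m$ and every $t\in(0,1]$:
\begin{enumerate}[label=(\roman*)]
\item Equation \eqref{eq:yde} has no strong solution.
\item Pathwise uniqueness fails. There are a filtration for which $B$ is an fBm, and two
adapted solutions $X$ and $Y$ from $a$, such that $X_t\neq Y_t$ almost surely.
\item For almost every path of $B$, the D-solutions from $a$ take uncountably many values
at time $t$.
\item For any deterministic sequence of partitions $\pi_n$ whose mesh tends to $0$, the Euler
scheme $X^{\pi_n}_t$ almost surely has no limit.
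\end{enumerate}
\end{corollary}

\begin{remark}
A YDE in finite dimension admits a flow which is measurable in space, even without
uniqueness \cite{brault1}. By (i), such a flow cannot in general be chosen adapted to the noise.
\end{remark}

\begin{proof}
Point (i) is immediate from Theorem~\ref{thm:main}. By Lemma~\ref{lem:euler}, a weak solution exists.
Its kernel $\mathsf K(B,\cdot)$ is carried by D-solutions, which gives (iii).

For (ii), write $B$ as the Mandelbrot--Van Ness integral of a two-sided Brownian motion $W$.
Given $W$, draw $X$ and $Y$ independently from $\mathsf K(B,\cdot)$. The conditional law of
$(X,Y)_{|[0,s]}$ depends only on $W_{|(-\infty,s]}$. So $W$ is a Brownian motion for the filtration
generated by $(W,X,Y)$, which is what it means for $B$ to be an fBm for this filtration.
Theorem~\ref{thm:main} gives $X_t\neq Y_t$.

For (iv), let $N$ be the set of paths of $B$ for which $X^{\pi_n}_t$ converges, and let $L(B)$ be the
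limit. Along a subsequence, $(B,X^{\pi_n})$ converges to a weak solution $(B,X)$ as in
Lemma~\ref{lem:euler}. Testing against $\ind_N(B)\min\{1,|X_t-L(B)|\}$, we find that $X_t=L(B)$ almost
surely on $\{B\in N\}$. By Theorem~\ref{thm:main}, $N$ is negligible.
\end{proof}

\section{Generic properties of the coefficients}\label{sec:generic}

\begin{definition}[Shy set, \cite{hunt}]
A Borel subset $N$ of $\cV$ is \emph{shy} if there is a random element $\Xi$ of $\cV$, with compactly
supported law, such that $\PP(\sigma_0+\Xi\in N)=0$ for every $\sigma_0\in\cV$. A subset of $\cE$ is
\emph{prevalent} in $\cE$ if its complement in $\cE$ is shy.
\end{definition}

A non-empty open set, such as $\cE$, is never shy.

\begin{theorem}[Generic absence of strong solutions]\label{thm:generic}
The set $\cI$ contains an open dense subset of $\cE$, and it is prevalent in $\cE$. Hence the
conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold, at all starting points, for a
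generic elliptic divergence-free coefficient, both in the sense of Baire and in the sense of
prevalence.
\end{theorem}

We obtain incoherent coefficients by adding a random series to an arbitrary one.

\begin{notation}[Random perturbation]
The matrices $uv^\top$, with $u$ and $v$ orthonormal, span the traceless matrices. We fix a basis
$(T_p)$ made of such matrices. Let $\widetilde\chi$ be a smooth function, equal to $1$ on $\frac14\uU$ and
supported in $\frac13\uU$. For $T_p=uv^\top$, the field
\[
  V_p(x)\eqdef(u\,\partial_v-v\,\partial_u)\big(\widetilde\chi(x)(v\cdot x)^2/2\big)
\]
is divergence-free, and is equal to $T_px$ on $\frac14\uU$. Let either $\tau_k=\tau\in(0,1]$ for all $k$, or
$\tau_k=1/k$. We denote by $\Xi$ the matrix field whose second column is
\[
  \sum_{k\geq1}\tau_k2^{-k\gamma}\sum_{q\in2^{-k}\ZZ^m}\sum_p\varepsilon_{k,q,p}V_p(2^k(x-q))
\]
and whose other columns vanish. The $\varepsilon_{k,q,p}$ are uniform signs, which are periodic in $q$
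and otherwise independent.
\end{notation}

The term of level $k$ is bounded by $C\tau_k2^{-k\gamma}$ and its Lipschitz constant by $C\tau_k2^{k(1-\gamma)}$.
The sum of the levels $k\geq k_0$ then has norm at most $C\sup_{k\geq k_0}\tau_k$ in $\cV$. When $\tau_k=1/k$,
the field $\Xi$ depends continuously on the signs, so that its law has compact support.

For $K\geq1$ and $n\geq1$, let $\Pi_{K,n}$ be the set of parameters $(\ell,z,A,\lambda)$ such that
$2^{-n-1}\leq\ell\leq2^{-n}$, $z=(x,y)\in\uM^2$ with $d(x,y)\geq n2^{-n}$, $|\lambda|=1$, and the two blocks of $A$
and their inverses have norms at most $K$.

\begin{lemma}\label{lem:code}
Let $\sigma_0\in\cV$ and $K\geq1$. There are constants $c,C>0$ such that, almost surely, for all large $n$
and all $(\ell,z,A,\lambda)\in\Pi_{K,n}$, some function $\vartheta$ supported in $\uU$ satisfies
\[
  \|\vartheta\|_{\cC^1}\leq n^C,\qquad
  \lambda\cdot\Gamma^{\sigma_0+\Xi}_{z,A,\ell}(\vartheta)\geq c\tau_n,\qquad
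  |\Gamma^{\sigma'}_{z,A,\ell}(\vartheta)|\leq C\|\sigma'\|_\gamma\ \text{ for all }\sigma'\in\cV.
\]
\end{lemma}

\begin{proof}
We first fix the parameters. Write $\lambda=(\lambda',\lambda'')$ and let $A'$ be the first block of $A$. By symmetry,
we assume that $|\lambda'|\geq1/2$. Since $m\geq2$, a matrix of rank one is not a multiple of the identity.
So $T\mapsto\lambda'\cdot TA'e_1$ does not vanish on all traceless matrices. By compactness,
$|\lambda'\cdot T_pA'e_1|\geq c_1$ for some $p$, where $c_1>0$ depends only on $K$.

Let $k\eqdef n+\lceil2\log_2n\rceil$ and $\rho\eqdef2^{-k}/\ell$, which is comparable to $n^{-2}$. Let $\mathcal Q$ be the set of
points of $2^{-k}\ZZ^m$ within $\ell/(2K)$ of $x$. For large $n$, its cardinality $N$ is at least $n^4/C$. Take a
smooth function $\chi$ of integral $1$ supported in $\frac14\uU$. Write $\varepsilon_q\eqdef\varepsilon_{k,q,p}$ and set
\[
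  \vartheta_q(\xi)\eqdef\rho^{1-\gamma-m}|\det A'|\,\chi\big(2^k(x+\ell A'\xi-q)\big),\qquad
  \vartheta\eqdef\frac1N\sum_{q\in\mathcal Q}\varepsilon_q\vartheta_q .
\]
These functions are supported in $\uU$, with $\cC^1$ norms at most $n^C$. The support of $\vartheta_q$ has
diameter at most $C\rho$. Moreover, $\int\vartheta_q=\rho^{1-\gamma}$ and $\|\nabla\vartheta_q\|_{L^1}\leq C\rho^{-\gamma}$. As
$\int\nabla\vartheta_q=0$,
\begin{equation}\label{eq:dualnorm}
  |\Gamma^{\sigma'}_{\tilde z,\tilde A,\tilde\ell}(\vartheta_q)|\leq C\|\sigma'\|_\gamma
\end{equation}
for all $\sigma'\in\cV$ and all $(\tilde\ell,\tilde z,\tilde A,\tilde\lambda)\in\Pi_{K,n}$. The same bound follows for $\vartheta$.

Let $\sigma^*$ be obtained from $\sigma_0+\Xi$ by removing the terms which carry the signs
$(\varepsilon_q)_{q\in\mathcal Q}$. For large $n$, these terms vanish within $K\ell$ of $y$. The one which carries
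$\varepsilon_q$ is seen by $\vartheta_q$ only, and it is affine where it is seen. After an integration by parts,
it contributes $\varepsilon_q\tau_kT_pA'e_1$ to the first block of $\Gamma^{\sigma_0+\Xi}_{z,A,\ell}(\vartheta_q)$. Therefore
\[
  \lambda\cdot\Gamma^{\sigma_0+\Xi}_{z,A,\ell}(\vartheta)
  =\tau_k\,\lambda'\cdot T_pA'e_1
  +\frac1N\sum_{q\in\mathcal Q}\varepsilon_q\,\lambda\cdot\Gamma^{\sigma^*}_{z,A,\ell}(\vartheta_q).
\]
The field $\sigma^*$ is independent of $(\varepsilon_q)_{q\in\mathcal Q}$, and its norm is bounded by a constant. By
\eqref{eq:dualnorm} and Hoeffding's inequality, the last term exceeds $c_1\tau_k/2$ in absolute value with
probability at most $2\exp(-N\tau_k^2/C)\leq2\exp(-n^2/C')$. Outside this event, $\vartheta$ or $-\vartheta$ gives a value
at least $c_1\tau_k/2\geq c_1\tau_n/4$.

We apply this at the points of a $2^{-2n}$-net of $\Pi_{K,n}$ with at most $2^{Cn}$ elements. By the
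Borel--Cantelli lemma, almost surely, the construction succeeds at all of them for $n$ large. For other
parameters, we use the function $\vartheta$ of a nearest point of the net. This changes
$\lambda\cdot\Gamma^{\sigma_0+\Xi}_{z,A,\ell}(\vartheta)$ by at most $Cn^C2^{-n\gamma}$, which is negligible compared with $\tau_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For any $\eta>0$, large $n$ and $\ell\in[2^{-n-1},2^{-n}]$, we have $\ell^{1-\eta}\geq n2^{-n}$ and
$n^C/(c\tau_n)\leq\ell^{-\eta}$. So a coefficient which is bounded by $K$ together with its inverse is incoherent as
soon as it satisfies the first two bounds of Lemma~\ref{lem:code}, with any constants.

Let $\sigma_0\in\cE$. Take a ball around $\sigma_0$, as small as we wish, in which the coefficients and their
inverses are bounded by some $K$. Choose $\tau_k=\tau$ so small that $\sigma_0+\Xi$ lies in this ball, and fix a
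realization of $\Xi$ for which Lemma~\ref{lem:code} holds. By the third bound, the second one remains true,
with $c/2$ in place of $c$, for $\sigma_0+\Xi+\sigma'$ whenever $\|\sigma'\|_\gamma\leq c\tau/(2C)$. Thus $\sigma_0+\Xi$ is an
interior point of $\cI$. The interior of $\cI$ is then dense in $\cE$.

Now take $\tau_k=1/k$ and any $\sigma_0\in\cV$. Applying Lemma~\ref{lem:code} for all integers $K$, we get
$\PP(\sigma_0+\Xi\in\cE\setminus\cI)=0$. It remains to see that $\cI$ is a Borel set. For fixed $\ell$, $z$, $z'$ and
$\lambda$, the supremum of $\lambda\cdot\Gamma^\sigma_{z,\Sigma(z'),\ell}(\vartheta)$, over the $\vartheta$ supported in $\uU$ with
$\|\vartheta\|_{\cC^1}\leq1$, is continuous in $\sigma$. Hence $\cI$ is a countable intersection of countable unions of
relatively closed subsets of $\cE$.
\end{proof}

\appendix

\section{Estimates on Young differential equations}

We use Young's inequality \cite{young}: if $f$ is $\alpha_1$-Hölder and $x$ is $\alpha_2$-Hölder on $[s,t]$ with
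$\alpha_1+\alpha_2>1$, then
\begin{equation}\label{eq:young}
  \Big|\int_s^t(f_v-f_s)\vd x_v\Big|\leq C\|f\|_{\alpha_1}\|x\|_{\alpha_2}(t-s)^{\alpha_1+\alpha_2}.
\end{equation}
It also holds for Riemann sums, with the semi-norms taken over the points of the partition.

We also use the following facts \cite[Chapters~10 and~11]{frizvictoir}. A YDE with smooth periodic vector
fields and an $H'$-Hölder driver $x$, $H'>1/2$, generates a flow of diffeomorphisms $\Phi$. It is the uniform
limit of the flows driven by mollifications of $x$, so it preserves volume when the vector fields are
divergence-free. For a constant $C$ which depends on $H'$ and on the vector fields,
\begin{equation}\label{eq:lip}
  \|\nabla\Phi_{t,s}\|_\infty\leq C\exp\big(C\|x\|_{H'}^{1/H'}\big),\quad0\leq s\leq t\leq1.
\end{equation}

\begin{lemma}[A priori bounds]\label{lem:young}
Let $H'\leq1$ satisfy $H'(1+\gamma)>1$. Let $x$ and $w$ be $H'$-Hölder paths, let $F$ be a bounded $\gamma$-Hölder
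matrix field, and let $Z$ be an $H'$-Hölder solution of $\vd Z=F(Z)\vd x+\vd w$ on $[0,1]$. Then
\[
  \|Z\|_{H'}+\sup_{s<t}\frac{|Z_{s,t}-F(Z_s)x_{s,t}-w_{s,t}|}{(t-s)^{H'(1+\gamma)}}
  \leq C\big(1+\|x\|_{H'}+\|w\|_{H'}\big)^{1/(1-\gamma)},
\]
where $C$ depends only on $H'$, $\gamma$ and a bound on $\|F\|_\infty+\|F\|_\gamma$.
\end{lemma}

\begin{proof}
By \eqref{eq:young}, the supremum is at most $C\|Z\|_{H'}^\gamma\|x\|_{H'}$. Hence
$\|Z\|_{H'}\leq C\|x\|_{H'}+\|w\|_{H'}+C\|Z\|_{H'}^\gamma\|x\|_{H'}$. The result follows since $\gamma<1$.
\end{proof}

\begin{lemma}[Limits of Euler schemes]\label{lem:euler}
Let $\sigma\in\cV$ and let $\pi_n$ be partitions whose mesh tends to $0$. There is a weak solution $(B,X)$ such
that, along a subsequence, $\EE F(B,X^{\pi_n})\to\EE F(B,X)$ for any bounded $F$ which is measurable in its
first argument and continuous in its second one.
\end{lemma}

\begin{proof}
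The proof of Lemma~\ref{lem:young} applies to the Euler scheme at the points of $\pi_n$. This is Davie's
estimate, see \cite{davie} and \cite[Lemma~1]{brault3}. Hence $(B,X^{\pi_n})$ is tight for the locally uniform
topology, and $X$ is a D-solution under any limit law. As the law of $B$ does not depend on $n$, Lusin's
theorem extends the convergence in law to the functions $F$ of the statement. For bounded $F_1$ and $F_2$,
with $F_1$ continuous, the identity
\[
  \EE\Big[F_1(X^{\pi_n}_{|[0,t]})\big(F_2(B)-\EE[F_2(B)\mid B_{|(-\infty,t]}]\big)\Big]=0
\]
then passes to the limit. This is the condition of Definition~\ref{def:weak}.
\end{proof}

\end{document}
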